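\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}

\newcommand{\EL}{\mathrm{EL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\Ct}{\widetilde{\mathrm{C}}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\sr}{\mathrm{sr}}
\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\nrm}{\vartriangleleft}

\title[Characters of subnormal subgroups of $\EL_d(R)$]{Characters of subnormal subgroups of $\EL_d(R)$ for an arbitrary commutative ring $R$}
\author{Claude}
\date{Autonomous unpublished manuscript}

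\begin{document}

\begin{abstract}
Let $R$ be any commutative unital ring and let $d\ge3$. We classify the characters of $\EL_d(R)$ and of each of its subnormal subgroups, including congruence subgroups of infinite index. The parameters are an ideal and an orbit closure in the unitary dual of an explicit, locally virtually nilpotent subquotient. For finitely generated $R$ the classification covers all subnormal subgroups of $\GL_d(R)$. We also extend the theorem of Lavi and Levit to $d=2$, for Noetherian rings of stable range one in which $2$ is invertible.
\end{abstract}

\maketitle

\section{Introduction}

Fix a commutative unital ring $R$, with no finiteness or countability assumption. Write $\EL_d(R)$ for the group generated by the elementary $d\times d$ matrices $e_{ij}(r)$. By a \emph{trace} on a group $\Gamma$ we mean a positive definite class function with value $1$ at the identity. The extreme traces are called \emph{characters} and form the set $\Ch(\Gamma)$. A trace is \emph{induced} from a normal subgroup if it vanishes off that subgroup.

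Lavi and Levit \cite{LL} determined $\Ch(\EL_d(R))$ when $R$ is finitely generated and $d>\max\{\sr(R),2\}$, where $\sr$ is the stable range. We determine the characters of $\EL_d(R)$ and of all its subnormal subgroups, for every $R$ and every $d\ge3$. We also treat the case $d=2>\sr(R)$ for Noetherian rings containing $1/2$.

\subsection*{Subnormal subgroups}
Let $J\nrm R$ be an ideal. The kernels of reduction modulo $J$ in $\GL_d(R)$ and $\SL_d(R)$ are denoted $\GL_d(J)$ and $\SL_d(J)$. The elements of $\GL_d(R)$ that are scalar modulo $J$ form the group $\Ct_d(J)$. The matrices $e_{ij}(x)$ with $x\in J$ generate a group $\F_d(J)$, whose normal closure in $\EL_d(R)$ is $\EL_d(J)$.

Assume that $d\ge3$. By a theorem of Wilson, Vaserstein and Vavilov \cite{Wil,Vas86,Vav}, every subnormal subgroup $\Gamma$ of $\GL_d(R)$ satisfies
\begin{equation}\label{eq:sandwich}
\EL_d(Q_0^m)\le\Gamma\le\Ct_d(Q_0)
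\end{equation}
for some ideal $Q_0$ and some $m\ge1$. This applies to subnormal subgroups of $\EL_d(R)$, since that group is normal in $\GL_d(R)$. We fix such a choice and put $Q=Q_0^m$. For $\Gamma=\EL_d(R)$ we have $Q=R$. The definitions below make sense for any pair $(\Gamma,Q)$ with $\EL_d(Q)\le\Gamma\le\GL_d(R)$.

\subsection*{Depth}
The \emph{depth} of an ideal $K\subset Q$ is the ideal
\[
K^*=\{a\in R : (QL)^na\subset K\text{ for some $n\ge1$ and some ideal $L$ with $|R/L|<\infty$}\}.
\]
If $R$ is Noetherian and $Q=R$, then $K^*$ is the largest ideal containing $K$ with finite index, as in \cite{LL}. In general $K^*/K$ may be infinite. Put
\[
\A(K)=\bigl(\Gamma\cap\Ct_d(K^*)\bigr)/\EL_d(K).
\]
An \emph{orbit closure} is the closure $O$ of a $\Gamma$-orbit in the unitary dual of $\A(K)$. We say that $O$ \emph{carries} a trace if the GNS representation of that trace is weakly contained in $O$. An orbit closure, or a trace on $\A(K)$, is \emph{essential} if it is non-trivial on $\EL_d(J)$ for every ideal $J$ with $K\subsetneq J\subset Q\cap K^*$.

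\subsection*{Main results}
The \emph{kernel ideal} $K_\varphi$ of a trace $\varphi$ on $\Gamma$ is the largest ideal $K\subset Q$ such that $\varphi=1$ on $\EL_d(K)$. Its \emph{level ideal} is $I_\varphi=K_\varphi^*$.

\begin{theorem}\label{thm:main}
Let $R$ be any commutative ring, let $d\ge3$, and let $\Gamma$ be a subnormal subgroup of $\EL_d(R)$. For every $\varphi\in\Ch(\Gamma)$,
\begin{itemize}
\item $\varphi$ is induced from $\Gamma\cap\Ct_d(I_\varphi)$,
\item $\A(K_\varphi)$ is a directed union of virtually nilpotent normal subgroups, and
\item the restriction of $\varphi$ to $\A(K_\varphi)$ is carried by a unique orbit closure $O_\varphi$, which is essential.
\end{itemize}
\end{theorem}

These data determine the character, and all possible data occur.

\begin{theorem}\label{thm:converse}
Let $R,d,\Gamma$ be as above and let $K\subset Q$ be an ideal. Then
\begin{itemize}
\item every orbit closure $O$ in the dual of $\A(K)$ carries exactly one $\Gamma$-invariant trace $\psi_O$, and
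\item if $O$ is essential, then the extension of $\psi_O$ by zero is a character of $\Gamma$. It is the only character $\varphi$ with $K_\varphi=K$ and $O_\varphi=O$.
\end{itemize}
\end{theorem}

Thus $\Ch(\Gamma)$ is in bijection with the set of pairs $(K,O)$ with $O$ essential. The trace $\psi_O$ is an average over $O$. It is a pointwise limit of convex combinations of $\Gamma$-translates of any normalized diagonal matrix coefficient of any member of $O$.

\begin{cor}\label{cor:weak}
Let $\Gamma$ be as above. Two characters of $\Gamma$ with the same kernel in $C^*(\Gamma)$ are equal.
\end{cor}

The classification extends beyond the elementary group. In particular it covers $\SL_d(R)$ for the rings of \cite{LL}, a case left open there.

\begin{theorem}\label{thm:general}
Let $R$ be any commutative ring, $d\ge3$ and $Q\nrm R$. Let $\Gamma$ be any subgroup of $\GL_d(R)$ containing $\EL_d(Q)$.
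\begin{enumerate}
\item Consider the pairs $(K,\psi)$ where $K\subset Q$ is an ideal and $\psi$ is an essential extreme point of the set of $\Gamma$-invariant traces on $\A(K)$. Extension by zero is a bijection from these pairs onto $\Ch(\Gamma)$.
\item Theorems \ref{thm:main} and \ref{thm:converse} and Corollary \ref{cor:weak} hold for all subnormal subgroups of $\SL_d(R)$ if $R$ is Noetherian of finite Krull dimension. They hold for all subnormal subgroups of $\GL_d(R)$ if $R$ is finitely generated.
\end{enumerate}
\end{theorem}

For general rings Corollary \ref{cor:weak} fails for $\GL_d(R)$, see \S\ref{sec:class}.

\subsection*{Examples}
\begin{enumerate}
\item Let $R$ be Noetherian and $\Gamma=\EL_d(R)$. Then $\A(K)$ is virtually abelian and the orbit closures are finite orbits (Lemma \ref{lem:central}). We recover the statement of \cite{LL}, for all $d\ge3$.

\item Let $\Gamma$ be the kernel of the evaluation map $\SL_d(\ZZ[x])\to\SL_d(\ZZ)$ at $x=0$, so that $Q=(x)$. The ideal $K=(x^3)$ has depth $\ZZ[x]$, and $\A(K)$ contains the integral Heisenberg group. So virtually abelian subquotients no longer suffice, even for normal subgroups of universal lattices.

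\item In an infinite domain $(0)^*=(0)$ whenever $Q\ne(0)$. Theorem \ref{thm:general} gives the following.
\begin{cor}
Let $R$ be an infinite domain and $d\ge3$. Suppose that $\Gamma\le\GL_d(R)$ contains $\EL_d(Q)$ for some $Q\ne(0)$. Then every character of $\Gamma$ is induced from the scalar matrices or is trivial on $\EL_d(K)$ for some $K\ne(0)$.
\end{cor}

\item Let $R=\ZZ\oplus D$, where $D=\ZZ[1/p]/\ZZ$ is an ideal of square zero. Let $\Gamma=\EL_d(R)$ with $d$ odd. Then $(0)^*=D$ and $\A(0)=\mathfrak{sl}_d(D)$, with dual $\mathrm M_d(\ZZ_p)/\ZZ_p$. The characters with kernel ideal $(0)$ are induced from Fourier transforms of invariant measures on adjoint $\SL_d(\ZZ_p)$-orbits that are non-zero modulo $p$.
\end{enumerate}

\subsection*{Rank one}
Recall that $\sr(R)=1$ means that $a+bR$ contains a unit whenever $aR+bR=R$. All semilocal rings have this property.

\begin{theorem}\label{thm:rankone}
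Let $R$ be Noetherian with $\sr(R)=1$ and $2\in R^\times$. Then Theorems \ref{thm:main} and \ref{thm:converse} hold for $\Gamma=\EL_2(R)=\SL_2(R)$ and $Q=R$. The groups $\A(K)$ are virtually abelian, the orbit closures are finite, and every character is induced from a finite dimensional representation.
\end{theorem}

We show in \S\ref{sec:class} that none of the three hypotheses on $R$ can be omitted.

\subsection*{Related work}
The general theory of characters goes back to Thoma \cite{Tho}, see also \cite{BH}. Bekka \cite{Bek} classified the characters of $\SL_d(\ZZ)$ for $d\ge3$. Peterson and Thom \cite{PT} treated $\SL_2$ over infinite fields and over localizations of orders in number fields with infinitely many units. For higher rank lattices see \cite{Pet,BoHo,DGGHL}. These results include congruence subgroups of finite index in arithmetic groups. The closest work to ours is \cite{LL}, from which we take the shape of the classification and much of the terminology.

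\subsection*{Further questions}
Two cases are not settled here.
\begin{enumerate}
\item For an arbitrary ring $R$, are the characters of $\SL_d(R)$ determined by orbit closures? We prove only part (1) of Theorem \ref{thm:general} in this generality.
\item Do Theorems \ref{thm:main} and \ref{thm:converse} hold for $\SL_2(R)$ when $R$ is a non-Noetherian ring of stable range one containing $1/6$?
\end{enumerate}

\subsection*{Synopsis}
In \S\ref{sec:depth} we detect depth by a pigeonhole property, and in \S\ref{sec:measures} we apply this to measures on the dual of $Q$. Character theory is the subject of \S\ref{sec:chars}, and matrix groups that of \S\ref{sec:groups}. We recognize the kernel ideal and the level ideal from spectral data in \S\ref{sec:kernel} and \S\ref{sec:level}. The vanishing theorem is proved in \S\ref{sec:induced}, and the main results are deduced in \S\ref{sec:class}.

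\subsection*{Scientific acknowledgements}
Bekka \cite{Bek} introduced the construction of central projections from overlapping abelian subgroups, as well as the use of Tits' lemma in this context. Lemma \ref{lem:comm} is an averaged form of a vanishing principle used in \cite{Bek,PT,LL}. Lemma \ref{lem:preusser} is an identity of Preusser \cite{Pre} with parameters inserted. The use of the diagonal group when $d=2$ is an idea of Peterson and Thom \cite{PT}. Lemma \ref{lem:poly} is a weak relative of the ergodic theorems of Walsh \cite{Wal} and Zorin-Kranich \cite{ZK}, and its proof borrows their degree reduction.

\section{Depth in commutative rings}\label{sec:depth}

Fix an ideal $Q\nrm R$. For an $R$-module $X$ put
\[
X_n=\{x\in X:(QL)^nx=0\text{ for some ideal $L$ with }|R/L|\le n\},\qquad X_\infty=\bigcup_nX_n.
\]
These sets increase with $n$, and intersecting ideals gives $X_n-X_n\subset X_{n^2}$. Note that $K^*/K=(R/K)_\infty$. We will use the fact that $y^{n!}$ is idempotent for every element $y$ of a ring of cardinality at most $n$.

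\begin{lemma}\label{lem:nil}
If $x\in X_n$ and $J\subset Q\cap\sqrt{\Ann(x)}$ is an ideal, then $J^{n(n+1)}x=0$.
\end{lemma}
\begin{proof}
Take $L$ as in the definition of $X_n$. We may enlarge it to contain $\Ann(x)$. The image of $J$ in $R/L$ is then a nil ideal in a ring with at most $n$ elements. Hence $J^n\subset L$ and $J^{n+1}\subset QL$.
\end{proof}

\begin{prop}\label{prop:pigeon}
For all $n,l\ge1$ there is $n'$ with the following property. If $x\in X\setminus X_{n'}$, then there are $r_1,\dots,r_l\in Q$ with $(r_i-r_j)x\notin X_n$ for all $i\ne j$.
\end{prop}
\begin{proof}
Suppose that every $l$-tuple in $Q$ has a difference in $S=\{r\in Q:rx\in X_n\}$. Let $\mathcal P$ be the set of primes containing $\Ann(x)$ but not $Q$. If $(QL)^nrx=0$, then each $\pp\in\mathcal P$ with $r\notin\pp$ contains $L$. So an element of $S$ avoids at most $n$ members of $\mathcal P$, and these have index at most $n$.

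Let $\pp\in\mathcal P$. The image of $Q$ in the domain $R/\pp$ is a non-zero ideal, so it has cardinality $|R/\pp|$. If this is at least $l$ then $S\not\subset\pp$. In all cases $|R/\pp|\le\max\{n,l\}$, and $\pp$ is maximal.

Suppose that $\mathcal P$ contains $l$ disjoint blocks of $n+1$ primes. The Chinese remainder theorem gives $r_i\in Q$ avoiding the primes of the $i$-th block and lying in those of the other blocks. No difference $r_i-r_j$ with $i\ne j$ belongs to $S$, a contradiction. Hence $L_0=\bigcap\mathcal P$ has index bounded in terms of $n$ and $l$. Here an empty intersection means $R$.

The ideal $J=QL_0$ lies in $\sqrt{\Ann(x)}$. By Lemma \ref{lem:nil} the set $S$ is contained in the ideal $J'=\{r\in Q:J^{n(n+1)}rx=0\}$. Therefore $|Q/J'|<l$. The module $Q/J'$ is killed by $\Ann(x)$, so $J$ kills each of its composition factors. Thus $J^{l+1}\subset J^lQ\subset J'$, and $J^{n(n+1)+l+1}x=0$. This puts $x$ in $X_{n'}$ for some $n'$ depending only on $n$ and $l$.
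\end{proof}

\subsection*{Noetherian rings}
The next lemma is needed mainly for $d=2$.

\begin{lemma}\label{lem:noeth}
Let $R$ be Noetherian.
\begin{enumerate}
\item There are countably many ideals of finite index, and their powers have finite index.
\item Every infinite ideal contains an element whose annihilator is a prime of infinite index.
\item Assume that $\sr(R)=1$ and $2\in R^\times$. If an ideal $J$ is infinite modulo an ideal $\fa$, then so is the set $\{\lambda^4:\lambda\in R^\times\cap(1+J)\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Each $L^k/L^{k+1}$ is a finitely generated $R/L$-module, which gives the claim on powers. The ideal generated by all elements $y^{2\cdot n!}-y^{n!}$ lies in every ideal of index at most $n$. All primes above it have finite index, so it has finite index itself.

(2) If all associated primes of a finitely generated module have finite index, then a power of their intersection kills the module, which is therefore finite.

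(3) Suppose that $x\in J$ and $(1+x)R+bR=R$. Then $(1+x)R+xbR=R$, so $1+x+xbR$ contains a unit. Hence every unit in the image of $1+J$ in a quotient of $R$ lifts to $R^\times\cap(1+J)$. In particular we may assume that $\fa=(0)$.

Let $\mathfrak m$ be a maximal ideal above the prime given by (2). The image of $J$ in $R_{\mathfrak m}$ is infinite. By Krull's intersection theorem, the cardinalities of its images $J_k\subset R/\mathfrak m^k$ have no finite bound. In the local ring $R/\mathfrak m^k$ the set $1+J_k$ contains at least $|J_k|/2$ units. The only square roots of $1$ there are $\pm1$, so the fourth power map on units is at most four-to-one.
\end{proof}

\section{Probability measures on $\widehat Q$}\label{sec:measures}

All measures are Radon measures. The symbol $\E_s$ denotes a fixed invariant mean on the abelian group over which $s$ ranges. Iterated means are taken in the order written.

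\begin{lemma}\label{lem:wander}
Let $\nu$ be a probability measure on a compact space. Let $W$ and $Z_s$ be Borel sets, where $s$ ranges over an abelian group. Suppose that each point of $W$ admits a neighborhood $U$ and elements $s_1,\dots,s_l$ such that, for every $s$, the sets $U\cap Z_{s+s_i}$ are pairwise disjoint. Then $\E_s\,\nu(W\cap Z_s)\le1/l$.
\end{lemma}
\begin{proof}
By regularity we may take $W$ compact. Partition it into finitely many Borel sets $W_k$, each inside such a neighborhood. For the corresponding elements $s_i$ we have $\sum_i\nu(W_k\cap Z_{s+s_i})\le\nu(W_k)$. Take the mean over $s$ and sum over $k$.
\end{proof}

Let $X=\widehat Q$ be the Pontryagin dual of $Q$, written additively. It is an $R$-module via $(r\chi)(x)=\chi(rx)$. The ideals of index at most $n$ form a closed subset of $\{0,1\}^R$, and $(QL)^n\chi=0$ is a closed condition on the pair $(L,\chi)$. Hence each $X_n$ is compact.

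\begin{prop}\label{prop:measures}
\leavevmode
\begin{enumerate}
\item Let $\nu$ be a probability measure on $X^2$ invariant under the maps $(\chi,\eta)\mapsto(\chi+r\eta,\eta)$ for $r\in Q$. Then $\nu\bigl(X_\infty\times(X\setminus X_\infty)\bigr)=0$.
\item Every probability measure $\mu$ on $X$ satisfies
\[
\E_{r\in Q}\,\E_{s\in Q}\,\E_{t\in Q}\ \widehat\mu(rst)\le\mu(X_\infty).
\]
\end{enumerate}
\end{prop}
\begin{proof}
Given $n$ and $l$, let $n'$ be provided by Proposition \ref{prop:pigeon} for $n^2$ and $l$. The conditions $(r_i-r_j)\eta\notin X_{n^2}$ are open in $\eta$. So Lemma \ref{lem:wander} gives, for every probability measure $\nu$ on $X^2$,
\[
\E_r\,\nu\{(\chi,\eta):\eta\notin X_{n'},\ \chi+r\eta\in X_n\}\le1/l.
\]
For invariant $\nu$ the left side equals $\nu(X_n\times(X\setminus X_{n'}))$. This proves (1).

For $\nu=\delta_0\times\mu$ we obtain $\E_r\,\mu\{r\chi\in X_n\}\le\mu(X_{n'})+1/l$. Apply this first to the measures $r_*\mu$ with $n=1$, and then to $\mu$. We get
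\[
\E_r\E_s\,\mu\{rs\chi=0\}\le\E_r\,\mu\{r\chi\in X_{n'}\}+1/l\le\mu(X_\infty)+2/l.
\]
Since $\E_t\,\widehat\mu(rst)=\mu\{rs\chi=0\}$, this proves (2).
\end{proof}

\section{Theory of characters}\label{sec:chars}

\subsection*{The GNS construction}
We recall some standard facts \cite{Tho,BH,Dix}. A trace on a group $G$ has the form $\varphi=\tau\circ\pi$. Here $\pi(G)$ generates a von Neumann algebra $M$ with a faithful normal tracial state $\tau$, acting on $L^2(M,\tau)$. The trace is a character if and only if $M$ is a factor.

For $H\le G$ let $p(H)\in\pi(H)''$ be the projection onto the $H$-invariant vectors. It is central if $H$ is normal. If $H$ is abelian then $p(H)=\E_h\pi(h)$ in the weak sense. Projections in $M$ satisfy $\tau(p\wedge p')\ge\tau(p)+\tau(p')-1$, and the same holds for the center-valued trace. Finite meets of projections in $M$ commute with increasing limits.

Let $N\nrm G$. A \emph{relative character} is an extreme point of the set of $G$-invariant traces on $N$. Equivalently, its von Neumann algebra has no $G$-invariant projection other than $0$ and $1$. Characters of $G$ restrict to relative characters. The extension by zero of a $G$-invariant trace on $N$ is a trace on $G$.

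We write $[x,y]=xyx^{-1}y^{-1}$.

\begin{lemma}\label{lem:comm}
Let $\varphi$ be a trace on $G$ and let $s\mapsto h(s)$ be a homomorphism from an abelian group to $G$. Then $\E_s\,\varphi([h(s),g])\ge|\varphi(g)|^2$ for all $g\in G$.
\end{lemma}
\begin{proof}
The left side is the squared norm of the projection of $\pi(g)\in L^2(M,\tau)$ onto the vectors fixed by conjugation by all $h(s)$. The unit vector $1$ is one of these.
\end{proof}

\subsection*{Virtually nilpotent groups}
Let $f$ be a map from a group $H$ to a unitary group. Say that $f$ has \emph{length} $0$ if $f\equiv1$. Say that it has length at most $c+1$ if, for every $k\in H$, the map $h\mapsto f(h)f(hk)^{-1}$ has length at most $c$.

\begin{lemma}\label{lem:poly}
If $f:H\to\mathcal U(\mathcal H)$ has finite length, then its weak mean is the same for all left invariant means on $H$.
\end{lemma}
\begin{proof}
We induct on the length. Let $T,T'$ be the means of $f$ for two left invariant means $m,m'$. Let $\mathcal K$ be the Hausdorff completion of $\ell^\infty(H,\mathcal H)$ for the form $m_k\langle\xi(k),\xi'(k)\rangle$, and let $V:\mathcal H\to\mathcal K$ be the inclusion of the constants. The formula
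\[
(\tilde f(h)\xi)(k)=f(h)f(hk)^{-1}\xi(k)
\]
defines a map $\tilde f:H\to\mathcal U(\mathcal K)$ of smaller length. Left invariance gives $V^*\tilde f(h)V=f(h)T^*$. By induction $TT^*=T'T^*$. Symmetrically $TT'^*=T'T'^*$. Hence $(T-T')(T-T')^*=0$.
\end{proof}

For a countable virtually nilpotent group $H$, every primitive ideal of $C^*(H)$ is maximal. This is due to Moore--Rosenberg \cite{MR} and Poguntke \cite{Pog}, see also \cite{EGM}. For finitely generated $H$, Howe \cite{How} and Kaniuth \cite{Kan} showed that the simple quotients have a unique trace. Our subquotients need not be finitely generated, so we prove the version that we need.

\begin{prop}\label{prop:nilpotent}
Let $H$ be virtually nilpotent and let $B$ be a prime quotient of $C^*(H)$. Then $B$ is simple and has a unique tracial state.
\end{prop}
\begin{proof}
Let $H_1\le H$ be countable and let $B_1\subset B$ be the $C^*$-algebra it generates. As $B_1$ is separable, some countable set of non-zero elements meets every non-zero closed ideal of $B_1$. For each pair $b,b'$ in this set choose $h\in H$ with $bhb'\ne0$, and adjoin these elements to $H_1$. Iterating, we enlarge $H_1$ to a countable subgroup generating a prime subalgebra. This subalgebra is separable, hence primitive, hence simple. So $B$ is a directed union of simple subalgebras and is simple. It has a tracial state by amenability.

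Let $\tau_1,\tau_2$ be extreme tracial states with factors $M_1,M_2$, and let $x\in H$. The scalar $\tau_i(x)$ lies in the $L^2(M_i)$-closed convex hull of the conjugates of $x$. Choose a countable subgroup $H_1\ni x$ such that conjugates by $H_1$ suffice for both $i$. Let $H_0\nrm H_1$ be nilpotent of finite index, with a transversal $S$ and a left F{\o}lner sequence $F_n$. Consider
\[
y_n=\frac1{|S||F_n|}\sum_{s\in S}\sum_{h\in F_n}shxh^{-1}s^{-1}\in B_1.
\]
In any unitary representation the map $h\mapsto hxh^{-1}$ on $H_0$ has finite length, because differencing replaces $x$ by $[x,k]$. By Lemma \ref{lem:poly}, the sequence $y_n$ converges weakly in every representation of $B_1$, and the limit commutes with $H_1$. In $M_i$ the limit is $\tau_i(x)$, since the closed convex hull of a unitary orbit contains only one fixed vector.

The function $\omega\mapsto\lim_n\omega(y_n)$ is a pointwise limit of continuous functions on the compact state space of $B_1$. By Baire's theorem it has a point of continuity. Since $B_1$ embeds in $M_i$, the normal states of $M_i$ restrict to a dense set of states of $B_1$ \cite[3.4.1]{Dix}. On this set the function equals $\tau_i(x)$. So $\tau_1(x)=\tau_2(x)$.
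\end{proof}

\subsection*{Virtually unipotent subgroups}
Call $N\nrm G$ \emph{virtually unipotent} if some iterated commutator $[N,G_0,\dots,G_0]$ is trivial, where $G_0\nrm G$ has finite index. Such a group $N$ is virtually nilpotent.

\begin{theorem}\label{thm:orbit}
Let $N$ be a directed union of virtually unipotent normal subgroups of $G$. Every $G$-orbit closure $O$ in the dual of $N$ carries a unique $G$-invariant trace $\psi_O$, whose GNS representation is weakly equivalent to $O$. The map $O\mapsto\psi_O$ is a bijection onto the set of relative characters.
\end{theorem}
\begin{proof}
Let $A\ne0$ be a quotient of $C^*(N)$ by a $G$-invariant ideal. Call it \emph{$G$-prime} if any two non-zero invariant ideals have non-zero product. We claim that such an algebra has a unique invariant state and no non-trivial closed invariant ideal.

First let $N$ be virtually unipotent, and let $\bar G$ be the image of $G$ in $\mathrm{Aut}(N)$. The image $\bar G_0$ of $G_0$ is nilpotent by the three subgroups lemma. So $(N\cap G_0)\rtimes\bar G_0$ is a nilpotent subgroup of finite index in $H=N\rtimes\bar G$. Divide the full crossed product $A\rtimes\bar G$ by a closed ideal that is maximal among those meeting $A$ trivially. We obtain a quotient $B\supset A$ of $C^*(H)$. Each non-zero closed ideal of $B$ meets $A$ non-trivially, so $B$ is prime.

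By amenability, any invariant state of $A$ extends to an $H$-invariant state of $B$, which is a tracial state. Proposition \ref{prop:nilpotent} shows that $A$ has exactly one invariant state and that it is faithful. Every proper invariant ideal is killed by an invariant state, again by amenability, and so is zero.

In general write $N=\bigcup N_\alpha$ and let $A_\alpha\subset A$ be generated by $N_\alpha$. If invariant ideals of $A_\alpha$ satisfy $J_1J_2=0$, then $J_1xJ_2=0$ for all $x\in N$. So $A_\alpha$ is $G$-prime. The claim passes from the $A_\alpha$ to their inductive limit $A$.

The quotient of $C^*(N)$ corresponding to $O=\overline{G\rho}$ is $G$-prime, because $\rho$ kills no non-zero invariant ideal of it and $\ker\rho$ is prime. Its invariant state $\psi_O$ is a faithful trace on this quotient, and so determines $O$. It is extreme by uniqueness.

Conversely, let $\psi$ be a relative character and let $A$ be the $C^*$-algebra of its GNS representation. Every non-zero invariant ideal of $A$ is weakly dense, so $A$ is $G$-prime. By the claim the spectrum of $A$ is the orbit closure $O$ of any of its points, and $\psi=\psi_O$.
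\end{proof}

The group $G$ acts on each $N_\alpha$ through an amenable quotient. So the closed convex hull of the orbit of any state carried by $O$ contains a state equal to $\psi_O$ on $N_\alpha$. This justifies the description of $\psi_O$ as an average.

\section{Subgroups of the group $\GL_d(R)$}\label{sec:groups}

\subsection*{Elementary matrices}
For $d\ge3$ and every ideal $J$, the group $\EL_d(J)$ is normal in $\GL_d(R)$ \cite{Sus}. Moreover
\begin{equation}\label{eq:standard}
[\EL_d(R),\Ct_d(J)]=\EL_d(J)\qquad\text{and}\qquad\EL_d(J^2)\le\F_d(J),
\end{equation}
see \cite{Vas81} and \cite{Tits} respectively. Matrix units are denoted $\epsilon_{ij}$.

\begin{lemma}\label{lem:preusser}
Let $d\ge3$ and $g\in\GL_d(R)$. Put $a=g_{23}$ and $h(r)=e_{21}(ra)e_{31}(-rg_{22})$. For all $r,s,t\in R$,
\[
\bigl[e_{12}(t),\ h(r)^{-1}\,[e_{32}(s),[h(r),g]]\,h(r)\bigr]=e_{32}(-arst).
\]
\end{lemma}
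\begin{proof}
Write $h=h(r)$. The matrices $gh^{-1}$ and $g$ have the same second row. So $\xi=gh^{-1}g^{-1}$ has the second row of the identity matrix. It therefore normalizes the abelian group $V$ generated by the groups $e_{i2}(R)$. As $[h,g]=h\xi$, we have
\[
h^{-1}[e_{32}(s),[h,g]]h=h^{-1}e_{32}(s)h\cdot\xi e_{32}(-s)\xi^{-1}\in e_{31}(ars)V.
\]
Since $e_{12}(t)\in V$, the left side of the identity equals $[e_{12}(t),e_{31}(ars)]$.
\end{proof}

\begin{lemma}\label{lem:entries}
Let $d\ge2$ and fix $i\ne j$. If all $\EL_d(R)$-conjugates of $g$ have their $(i,j)$ entry in an ideal $J$, then $g\in\Ct_d(J)$.
\end{lemma}
\begin{proof}
Conjugation by signed permutation matrices shows that all off-diagonal entries of all conjugates lie in $J$. The $(k,l)$ entry of $e_{kl}(1)ge_{kl}(-1)$ is congruent to $g_{ll}-g_{kk}$.
\end{proof}

For $d=2$ we write $u(x)=e_{12}(x)$, $v(x)=e_{21}(x)$ and $t(\lambda)=\mathrm{diag}(\lambda,\lambda^{-1})$. The following is well known.

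\begin{lemma}\label{lem:sl2}
If $\sr(R)=1$, then $\EL_2(J)=\SL_2(J)$ for every ideal $J$, and $\SL_2(y^2R)\le\F_2(yR)$ for every $y\in R$.
\end{lemma}
\begin{proof}
Let $g\in\SL_2(J)$ have first column $(a,c)$. Since $aR+(a-1)cR=R$, left multiplication by an element of $u(J)$ makes the corner entry a unit. So $\SL_2(J)$ is generated by $\F_2(J)$ and the matrices $t(\alpha)$ with $\alpha\in R^\times\cap(1+J)$. If $\alpha=1+xx'$ then
\[
t(\alpha)=v(-x'/\alpha)\,u(x)\,v(x')\,u(-x/\alpha).
\]
Take $x'=1$ for the first statement and $x,x'\in yR$ for the second.
\end{proof}

\subsection*{The subquotients $\A(K)$}

\begin{prop}\label{prop:unipotent}
Let $\Gamma$ be as in Theorem \ref{thm:main} or Theorem \ref{thm:general}(2). Then $\A(K)$ is a directed union of virtually unipotent normal subgroups of $\Gamma/\EL_d(K)$.
\end{prop}
\begin{proof}
The ideal $K^*$ is the directed union of the ideals $J=\{a:(QL)^na\subset K\}$. Fix one of them and put $\Gamma_0=\Gamma\cap\GL_d(L)$. This subgroup has finite index, and it lies in $\Ct_d(Q_0\cap L)$ by \eqref{eq:sandwich}. If $g\in\Ct_d(J_1)$ and $h\in\Ct_d(J_2)$, then $gh-hg$ has entries in $J_1J_2$. As $(Q_0\cap L)^{m+1}\subset QL$, taking $(m+1)n$ commutators gives
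\[
[\Gamma\cap\Ct_d(J),\Gamma_0,\dots,\Gamma_0]\le\Gamma\cap\GL_d(K).
\]
It remains to descend from $\Gamma\cap\GL_d(K)$ to $\EL_d(K)$ by further commutators with a normal subgroup of finite index. If $\Gamma\le\EL_d(R)$, one commutator suffices by \eqref{eq:standard}.

In the other two cases let $D=\{(x,y)\in R^2:x-y\in K\}$, a ring that is finitely generated as an $R$-module. Bak \cite{Bak} proved that $\SL_d(D)/\EL_d(D)$ is nilpotent for $d\ge3$ and every commutative Noetherian ring $D$ of finite Krull dimension.

If $D$ is finitely generated, then $\GL_d(D)/\EL_d(D)$ is virtually nilpotent. Indeed, let $D'$ be the quotient of $D$ by its nilradical. By Gaussian elimination this group embeds in $D^\times\times\GL_d(D')/\EL_d(D')$. The unit group of $D'$ is finitely generated \cite{Sam}, so the scalars and $\SL_d(D')$ generate a subgroup of finite index in $\GL_d(D')$. Bak's theorem now applies to $D'$.

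Embed $\Gamma$ in $\GL_d(D)$ diagonally, and embed $\Gamma\cap\GL_d(K)$ by $h\mapsto(h,1)$. We find a finite index subgroup $\Gamma_1\nrm\Gamma$ such that $(h,1)\in\EL_d(D)$ for all $h$ in some iterated commutator $[\Gamma\cap\GL_d(K),\Gamma_1,\dots,\Gamma_1]$. The two components of an element of $\EL_d(D)$ agree modulo $\EL_d(K)$, as one checks on generators. Hence $h\in\EL_d(K)$.
\end{proof}

\begin{lemma}\label{lem:central}
Let $R$ be Noetherian and $\Gamma=\EL_d(R)$. Assume that $d\ge3$, or that $d=2$ and $\sr(R)=1$. Then a subgroup of finite index in $\A(K)$ is central in $\Gamma/\EL_d(K)$. Each orbit closure $O$ is a finite orbit of finite dimensional representations, and $\psi_O$ is the normalized trace of their direct sum.
\end{lemma}
\begin{proof}
Here $K^*/K$ is finite. For $g\in\Ct_d(K^*)$ the matrices $g\epsilon_{ij}g^{-1}-\epsilon_{ij}$ have entries in $K^*$, and their classes modulo $K$ determine the coset $g\Ct_d(K)$. So $\Gamma\cap\Ct_d(K)$ has finite index in $\Gamma\cap\Ct_d(K^*)$. It is central modulo $\EL_d(K)$ by \eqref{eq:standard} or Lemma \ref{lem:sl2}. All members of $O$ restrict to the same scalars on this subgroup, so they factor through one finite dimensional algebra. The rest follows from Theorem \ref{thm:orbit}.
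\end{proof}

\section{The kernel ideal $K_\varphi$}\label{sec:kernel}

Let $\EL_d(Q)\le\Gamma\le\GL_d(R)$ with $d\ge3$, or let $\Gamma=\EL_2(R)$ and $Q=R$. Call a trace $\varphi$ on $\Gamma$ \emph{homogeneous} if $p(\EL_d(J))\in\{0,1\}$ for every ideal $J\subset Q$. Equivalently, $p(\EL_d(J))\ne0$ implies $J\subset K_\varphi$.

Characters are homogeneous, since these projections are central. Homogeneity and the kernel ideal are preserved under restriction to $\EL_d(Q)$. They are also inherited by any trace dominated by a multiple of $\varphi$, whose GNS representation is contained in that of $\varphi$.

Assume that $d\ge3$. A \emph{root} is a matrix $T=w\epsilon_{ij}w^{-1}$ with $i\ne j$ and $w\in\EL_d(R)$. The abelian groups $1+QT$ generate $\EL_d(Q)$. Let $\mathcal T$ consist of the roots $\epsilon_{ij}$ and $e_{j1}(1)\epsilon_{1j}e_{j1}(-1)$. They come from a basis of the group of integer matrices of trace zero.

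\begin{prop}\label{prop:gap}
Let $\varphi$ be a homogeneous trace on $\EL_d(Q)$ and let $B\subset Q$ be an ideal. If $\sum_{T\in\mathcal T}\tau\bigl(1-p(1+BT)\bigr)<1/2$, then $QB\subset K_\varphi$.
\end{prop}
\begin{proof}
Let $F$ be generated by the groups $1+BT$ with $T\in\mathcal T$, and put $p=p(F)$. Then $\tau(p)>1/2$. Since $\EL_d(B^2)\le F$, homogeneity gives $B^2\subset K_\varphi$. Put $Z=\EL_d(B)\cap\GL_d(B^2)$. By \eqref{eq:standard} the group $\pi(Z)$ is central in $M$. The map $h\mapsto h-1$ embeds $\EL_d(B)/Z$ in the additive group of trace zero matrices over $B/B^2$, and $F$ maps onto that group. Hence $\EL_d(B)=ZF$.

Let $q\ne0$ be the central projection on which the center-valued trace of $p$ exceeds $1/2$. Fix $f\in F$ and $w\in\EL_d(Q)$. Write $w^{-1}fw=zf'$ with $z\in Z$ and $f'\in F$. On the range of $p^w=\pi(w)p\pi(w)^*$, the operator $\pi(f)$ agrees with the central unitary $\pi(z)$. On the range of $p$ it is the identity. So $\pi(z)-1$ kills $p\wedge p^w$. The central support of this meet dominates $q$, whence $\pi(z)q=q$ and $\pi(f)p^wq=p^wq$.

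The supremum of the projections $p^w$ is central and dominates $q$. Thus $\pi(f)q=q$ for all $f\in F$, and $\pi(\EL_d(B))q$ is central. The group $[\EL_d(Q),\EL_d(B)]$ therefore fixes the range of $q$. It contains $\EL_d(QB)$, so $QB\subset K_\varphi$ by homogeneity.
\end{proof}

\section{The level ideal $I_\varphi$}\label{sec:level}

Let $d\ge3$ and let $\varphi$ be a homogeneous trace on $\EL_d(Q)$. Fix $a\in R$. For a root $T$, let $P_T$ be the projection valued measure on $X=\widehat Q$ of the representation $x\mapsto\pi(1+axT)$. Put $\mu_T=\tau\circ P_T$.

\begin{lemma}\label{lem:zeroone}
The projection $P_T(X_\infty)$ is independent of $T$ and central in $M$.
\end{lemma}
\begin{proof}
Let $T=w\epsilon_{ij}w^{-1}$ and $T'=w\epsilon_{ik}w^{-1}$ with $i,j,k$ distinct. Let $\nu$ be the measure on $X^2$ with $\widehat\nu(x,y)=\varphi(1+axT+ayT')$. Conjugation by $we_{jk}(-r)w^{-1}$ shows that $\widehat\nu(x,y)=\widehat\nu(x,y+rx)$ for $r\in Q$. Proposition \ref{prop:measures}(1) and the faithfulness of $\tau$ give $P_T(X_\infty)\le P_{T'}(X_\infty)$. Equality holds by symmetry.

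The same argument applies to two positions in one column. As $d\ge3$, the projection attached to $w\epsilon_{ij}w^{-1}$ depends only on $w$. The elements $w$ and $we_{ij}(r)$ give the same root $w\epsilon_{ij}w^{-1}$ for every $r\in R$. So the projection does not depend on $w$ either. It commutes with every $\pi(1+QT)$ and is therefore central.
\end{proof}

\begin{theorem}\label{thm:level}
If $\mu_T(X_\infty)>0$ for some root $T$, then $a\in I_\varphi$.
\end{theorem}
\begin{proof}
Cut down by the central projection of Lemma \ref{lem:zeroone}. This preserves homogeneity and $K=K_\varphi$. So we may assume that $\sigma=\sum_{T\in\mathcal T}\mu_T$ is concentrated on $X_\infty$.

Put $\fa=\{r\in R:raQ^2\subset K\}$. For every ideal $J$ we have $p(1+aQJT)=P_T\{J\chi=0\}$. It follows that $\fa Q\chi=0$ for $\sigma$-almost every $\chi$. Proposition \ref{prop:gap} also gives
\begin{equation}\label{eq:gap}
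\sigma\{J\chi\ne0\}<1/2\quad\Longrightarrow\quad J\subset\fa.
\end{equation}
Choose $n$ with $\sigma(X\setminus X_n)<1/4$. The ideal $L$ witnessing that $\chi\in X_n$ may vary with $\chi$. We now replace it by a single ideal.

Let $\mathcal P$ be the set of primes containing $\fa$ but not $Q$. For $y\in R$ put
\[
Y(y)=\{\chi\in X_n:(yQ)^n\chi\ne0\}.
\]
If $\chi\in Y(y)$, then $y$ lies in no ideal $L$ witnessing $\chi\in X_n$. If $y$ avoids some $\pp\in\mathcal P$, then $(yQ)^n\not\subset\fa$, and $\sigma(Y(y))>1/4$ by \eqref{eq:gap}.

The set $Y(x^{2\cdot n!}-x^{n!})$ is empty for every $x$. So for $\pp\in\mathcal P$ the domain $R/\pp$ satisfies the identity $x^{2\cdot n!}=x^{n!}$ and is a finite field. Given distinct $\pp_1,\dots,\pp_k\in\mathcal P$, choose $x_i\equiv\delta_{ij}\pmod{\pp_j}$ and put
\[
y_i=x_i^{n!}\prod_{j\ne i}\bigl(1-x_j^{n!}\bigr)\notin\pp_i.
\]
The $y_i$ are pairwise orthogonal idempotents modulo any ideal of index at most $n$. So each $\chi$ belongs to at most $n$ of the sets $Y(y_i)$, and $k/4\le n\,\sigma(X)$. We conclude that $L_0=\bigcap\mathcal P$ has finite index.

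The ideal $J=QL_0$ lies in $\sqrt{\fa Q}$. By Lemma \ref{lem:nil}, the ideal $J^{n(n+1)}$ kills almost every $\chi\in X_n$. By \eqref{eq:gap} it is contained in $\fa$. Hence $(QL_0)^{n(n+1)+2}a\subset K$.
\end{proof}

\section{The character $\varphi$ is induced from $\Gamma\cap\Ct_d(I_\varphi)$}\label{sec:induced}

\begin{theorem}\label{thm:vanish}
Let $\Gamma$ be as in Theorem \ref{thm:general}(1) or Theorem \ref{thm:rankone}. Every homogeneous trace $\varphi$ on $\Gamma$ is induced from $\Gamma\cap\Ct_d(I_\varphi)$.
\end{theorem}

\subsection*{Higher rank}
\begin{proof}[Proof of Theorem \ref{thm:vanish} for $d\ge3$]
Suppose that $\varphi(g)\ne0$. Let $w\in\EL_d(R)$, and put $a=(w^{-1}gw)_{23}$ and $T=w\epsilon_{32}w^{-1}$. Apply Lemma \ref{lem:preusser} to $w^{-1}gw$ with $r,s,t\in Q$, and conjugate the identity by $w$. Its three one-parameter subgroups then lie in $\EL_d(Q)\le\Gamma$. Three applications of Lemma \ref{lem:comm}, together with the Cauchy--Schwarz inequality, give
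\[
|\varphi(g)|^8\le\E_r\E_s\E_t\ \varphi(1+arstT).
\]
The sign of $t$ does not affect the inner mean. By Proposition \ref{prop:measures}(2) the right side is at most $\mu_T(X_\infty)$. Theorem \ref{thm:level} gives $a\in I_\varphi$. As $w$ was arbitrary, Lemma \ref{lem:entries} completes the proof.
\end{proof}

\subsection*{Rank one}
Let $R$ be as in Theorem \ref{thm:rankone} and let $\varphi$ be a trace on $\SL_2(R)$. By Lemma \ref{lem:noeth}(1), the set $X_\infty$ consists of those $\chi\in X=\widehat R$ for which $R\chi$ is finite. For $c\in R$ put
\[
q^+(c)=\bigvee_Lp(u(cL)),\qquad q^-(c)=\bigvee_Lp(v(cL)),
\]
where $L$ runs over the countably many ideals of finite index. If $P$ is the projection valued measure of $\pi\circ u$, then $q^+(c)=P\{c\chi\in X_\infty\}$.

\begin{prop}\label{prop:torus}
Suppose that $\varphi(g)\ne0$ and let $c=g_{21}$. Then $q^+(c)\ne0$. If $g=v(c)$, then $q^+(c)\wedge q^-(c)\ne0$.
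\end{prop}
\begin{proof}
Write $q=q^+(c)$. Choose $L$ of finite index such that $p=p(u(cL))$ satisfies $\tau(q-p)<|\varphi(g)|^2$. The elements $s\in L$ for which $\lambda_s=1+sc$ is a unit form an abelian group under $s\circ s'=s+s'+css'$. Means over $s$ refer to this group.

We claim that any family of matrices $b_s\in t(\lambda_s^2)u(R)$ satisfies
\begin{equation}\label{eq:free}
\E_s\,\bigl|\tau\bigl(\pi(b_s)(1-q)\bigr)\bigr|=0.
\end{equation}
Conjugation by $u(x)$ fixes $q$ and sends $b_s$ to $b_su((\lambda_s^{-4}-1)x)$. Averaging over $x\in R$ bounds the absolute value in \eqref{eq:free} by $\tau\bigl(P\{\lambda_s^4\chi=\chi,\ c\chi\notin X_\infty\}\bigr)$. If $c\chi\notin X_\infty$, then $cL$ is infinite modulo $\Ann(\chi)$. By Lemma \ref{lem:noeth}(3) there are then infinitely many distinct points $\lambda_s^4\chi$. Distinctness of finitely many of them is an open condition on $\chi$. So Lemma \ref{lem:wander} applies for every $l$ and proves the claim.

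The matrix $W=\epsilon_{12}g$ satisfies $W^2=cW$ and $\det(1+sW)=\lambda_s$. Hence $h(s)=\lambda_s^{-1}(1+sW)^2$ defines a homomorphism to $\SL_2(R)$. Put $r=s\circ s$, so that $1+rc=\lambda_s^2$. Then
\[
[h(s),g]=\begin{pmatrix}\lambda_s^2&rg_{22}\\0&1\end{pmatrix}
\begin{pmatrix}1&rg_{11}\\0&\lambda_s^2\end{pmatrix}^{-1}
=t(\lambda_s^2)\,u(y_s),
\]
where $y_s=r\lambda_s^{-4}(g_{22}-\lambda_s^2g_{11})$. Lemma \ref{lem:comm} and \eqref{eq:free} give
\[
|\varphi(g)|^2\le\E_s\,\tau\bigl(\pi(t(\lambda_s^2)u(y_s))\,q\bigr).
\]
In particular $q\ne0$. By the choice of $L$, this mean remains non-zero when $q$ is replaced by $p$.

If $g=v(c)$ then $y_s\in cL$, so $\pi(u(y_s))p=p$. Therefore the projection $z=\E_s\,\pi(t(\lambda_s^2))$ is non-zero. Applying \eqref{eq:free} to $b_s=t(\lambda_s^2)$ gives $z\le q^+(c)$. Conjugation by the Weyl element fixes $z$ and sends $q^+(c)$ to $q^-(c)$. Hence $z\le q^-(c)$ as well.
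\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanish} for $d=2$]
By Lemma \ref{lem:sl2} we may pass to $R/K_\varphi$. Then $p(\SL_2(J))=0$ for every non-zero ideal $J$. Suppose that $\varphi(g)\ne0$ and $g\notin\Ct_2(I_\varphi)$. By Lemma \ref{lem:entries} we may assume that $c=g_{21}$ generates an infinite ideal.

Proposition \ref{prop:torus} gives $p(u(cL))\ne0$ for some $L$ of finite index. The ideal $cL$ is infinite. By Lemma \ref{lem:noeth}(2) it contains an element $x$ whose annihilator $\pp$ is a prime of infinite index. Thus $p(u(xR))\ne0$, and no ideal of finite index lies in $\pp$.

First suppose that $x\notin\pp$. The mean of $\varphi$ over the infinite group $v(xR)$ is positive, as this group is conjugate to $u(xR)$. So $\varphi(v(y))\ne0$ for some non-zero $y\in xR$, and necessarily $y\notin\pp$. By Proposition \ref{prop:torus}, we have $p(\F_2(yL'))\ne0$ for some $L'$ of finite index. Choose $y'\in yL'\setminus\pp$. Lemma \ref{lem:sl2} gives $p(\SL_2(y'^2R))\ne0$ with $y'^2\ne0$, a contradiction.

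Now suppose that $x\in\pp$, so that $x^2=0$ and $\SL_2(xR)\cong\mathfrak{sl}_2(xR)$ is abelian. We claim that $p(u(xR))\le q^-(x)$. The projection $q'=1-q^-(x)$ commutes with the group $v(R)\SL_2(xR)$. If it is non-zero, then $\varphi'=\tau(q'\pi(\cdot))/\tau(q')$ is a trace on that group. The measure $\mu'$ with $\widehat{\mu'}(y)=\varphi'(v(-2xy))$ gives no mass to $X_\infty$, because $2$ is a unit. We have
\[
[v(r_3),[v(r_2),u(xr_1)]]=v(-2xr_1r_2r_3).
\]
Lemma \ref{lem:comm} and Proposition \ref{prop:measures}(2) give $\E_{r_1}|\varphi'(u(xr_1))|^4\le\mu'(X_\infty)=0$. Hence $\tau(q'p(u(xR)))=0$, as claimed.

Conjugation by $u(1)$ fixes $p(u(xR))$, so this projection also lies below the corresponding conjugate of $q^-(x)$. Hence for some $L'$ of finite index the three groups
\[
u(xL'),\qquad v(xL'),\qquad u(1)v(xL')u(-1)
\]
have a common non-zero invariant vector. They generate $\SL_2(xL')$, and $xL'\ne(0)$. This is again a contradiction.
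\end{proof}

\section{Classification of characters}\label{sec:class}

The following argument applies to every group covered by Theorem \ref{thm:vanish}, including the case $d=2$.

\begin{proof}[Proof of Theorem \ref{thm:general}(1)]
A character $\varphi$ is homogeneous. By Theorem \ref{thm:vanish} it is the extension by zero of a relative character of $\A(K_\varphi)$. This relative character is essential by the maximality of $K_\varphi$.

Conversely, let $(K,\psi)$ be as in the statement and let $\varphi$ be the extension of $\psi$ by zero. Suppose that $J\subset Q$ and $p(\EL_d(J))\ne0$. Then $p(\EL_d(J\cap K^*))$ is a non-zero $\Gamma$-invariant projection in the von Neumann algebra of $\psi$, so it equals $1$. As $\psi$ is essential, $J\cap K^*\subset K$.

It follows that $x\mapsto\varphi(e_{12}(x))$ is the indicator function of $J\cap K$ on $J$. Its mean is $\tau(p(e_{12}(J)))>0$, so $J/(J\cap K)$ is finite. The annihilator of this module has finite index. Thus $J\subset K^*$, and so $J\subset K$. We have shown that $\varphi$ is homogeneous with kernel ideal $K$. In particular $\varphi$ determines the pair $(K,\psi)$.

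Any trace occurring in a convex decomposition of $\varphi$ is homogeneous with kernel ideal $K$. By Theorem \ref{thm:vanish} it vanishes off $\Gamma\cap\Ct_d(K^*)$. On that subgroup it equals $\psi$, since $\psi$ is extreme. So $\varphi$ is a character.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main}, \ref{thm:converse}, \ref{thm:general}(2) and \ref{thm:rankone}]
The subgroup $\A(K)$ of $\Gamma/\EL_d(K)$ satisfies the hypothesis of Theorem \ref{thm:orbit}. This is Proposition \ref{prop:unipotent} for $d\ge3$ and Lemma \ref{lem:central} for $d=2$. So its relative characters correspond bijectively to orbit closures. Since $\psi_O$ is weakly equivalent to $O$, one is essential if and only if the other is. Combine this with the bijection just proved. The additional statements for $d=2$ are in Lemma \ref{lem:central}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:weak}]
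The kernel in $C^*(\Gamma)$ determines $K_\varphi$. It also determines the weak equivalence class of the restriction to $\A(K_\varphi)$, and hence $O_\varphi$.
\end{proof}

\subsection*{Necessity of the hypotheses}
Each of the first three examples drops one hypothesis of Theorem \ref{thm:rankone}. Each gives a character of $\SL_2(R)$ with $K_\varphi=I_\varphi=(0)$ that is not induced from the scalars. Recall that the indicator function of a normal subgroup is a character when all non-trivial conjugacy classes of the quotient are infinite.

\begin{enumerate}
\item Let $k$ be an imperfect field of characteristic $2$, with subfield of squares $k_0$, and let $R=k[\varepsilon]/(\varepsilon^2)$. The elements of $\SL_2(\varepsilon R)$ with off-diagonal entries in $k_0\varepsilon$ form a normal subgroup with quotient $\SL_2(k)\ltimes(k/k_0)^2$. Take its indicator function.

\item Let $R=\QQ[x]$. By Nagao's theorem \cite{Nag}, the group $\SL_2(R)$ is the amalgam of $\SL_2(\QQ)$ and the upper triangular subgroup over their intersection. So it has an endomorphism that fixes $\SL_2(\QQ)$ and deletes the linear term of $f$ in each $u(f)$. Take the indicator function of the preimage of $\{\pm1\}$.

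\item Let $\Omega$ be the Cantor set and $R=C(\Omega,\mathbb F_3)$. Abelianizing $\SL_2(\mathbb F_3)$ gives a homomorphism $\SL_2(R)\to R$ sending $u(f)$ to $f$. The ring $R$ is countable and its non-zero ideals are infinite. So almost every element of $\widehat R$ is non-trivial on all non-zero ideals. Compose the homomorphism with such an element.
\end{enumerate}

Finally, Corollary \ref{cor:weak} fails for $\GL_4(R)$ with $R=C(S^3\times\Omega,\mathbb R)$. The homotopy classes of maps $S^3\to\GL_4(\mathbb R)$ form the group $\ZZ^2\rtimes\{\pm1\}$, where $-1$ exchanges the classes of left and right quaternion multiplication. This group maps onto $\ZZ\rtimes\{\pm1\}$. Hence $\GL_4(R)$ maps onto
\[
H=C(\Omega,\ZZ)\rtimes C(\Omega,\{\pm1\}).
\]
Give $\Omega$ a non-atomic probability measure of full support. For $\beta>0$, the function $f\mapsto\exp(-\beta\int f^2)$ is the Fourier transform of a Gaussian measure of full support on the dual of $C(\Omega,\ZZ)$. The sign changes act on this measure essentially freely. They act ergodically because their representation on $L^2(\Omega)$ is weakly mixing. The extensions by zero are therefore distinct characters of $H$, all weakly equivalent to the regular representation.

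\end{document}
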